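\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\HH}{\mathbb{H}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Bass}{\mathrm{Bass}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\trho}{\widetilde{\rho}}
\newcommand{\brho}{\overline{\rho}}
\newcommand{\bt}{\bar{t}}

\begin{document}

\title{Prescribing the small eigenvalues of hyperbolic 3-manifolds by grafting}
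\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
  We show how to graft hyperbolic 3-manifolds onto a much larger one along
  totally geodesic surfaces, so that each graft contributes exactly one
  Laplace eigenvalue that stays below $1$, at a location of our choice.

  Two results follow. First, for any $0 \leq \mu_1 \leq \cdots \leq \mu_k \leq 1$
  there are closed arithmetic hyperbolic 3-manifolds, with injectivity radius
  tending to infinity, whose first $k$ positive eigenvalues tend to
  $\mu_1, \dots, \mu_k$ and whose next eigenvalue tends to $1$. Second, we
  prove Sarnak's bass note conjecture in dimension three: the closure of the
  set of spectral gaps of finite-volume hyperbolic 3-orbifolds is the union of
  $[0,1]$ and an infinite bounded discrete set.
\end{abstract}

\section{Introduction}

Which numbers can be the low eigenvalues of a space whose local geometry is
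fixed? Sarnak \cite{Sar23} has promoted this question for regular graphs and
for locally symmetric spaces. We study it for hyperbolic 3-manifolds. By Mostow
rigidity these cannot be deformed, so an eigenvalue can only be moved by
changing the topology.

\begin{definition}
  Let $X$ be a hyperbolic 3-orbifold of finite volume. We write
  $0 = \lambda_0(X) \leq \lambda_1(X) \leq \cdots$ for the min-max values of
  its Laplacian, which are its eigenvalues when $X$ is compact. The spectral
  gap $\lambda_1(X)$ is also called the \textit{bass note}. We denote by
  $\Bass$ the set of bass notes of all connected $X$.
\end{definition}

The spectrum of $\HH^3$ is $[1, \infty)$, and the number $1$ plays the role that
$2\sqrt{d-1}$ plays for $d$-regular graphs. The counterpart of the
Alon-Boppana bound is the following.

\begin{theorem}[\cite{Che75}] \label{thm:cheng}
  If $X$ has $j + 1$ points at pairwise distance at least $2r$, then
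  $\lambda_j(X) \leq 1 + \pi^2 / r^2$.
\end{theorem}

(This also holds for orbifolds. Periodizing the Dirichlet ground state of a
ball of radius $r$ in $\HH^3$ gives a nonnegative subsolution, whose Rayleigh
quotient is at most $1 + \pi^2/r^2$.) Sarnak conjectured that this is the only
constraint on the limit points of bass notes.

\begin{conjecture}[{\cite[Lecture 1]{Sar23}, as stated in \cite{HPRT25}}]
  \label{conj:sarnak}
  We have $\overline{\Bass} = [0,1] \cup E$, where $E \subset (1, \infty)$ is
  bounded, discrete and infinite.
\end{conjecture}

The corresponding limit points are known for graphs and surfaces. Alon-Wei
\cite{AW23} showed that the limit points of the second eigenvalue of
$d$-regular graphs fill $[2\sqrt{d-1}, d]$, and Dong-McKenzie \cite{DM24}
proved that any fixed number of top eigenvalues can be prescribed at once.
Building on Hide-Magee \cite{HM23}, Magee \cite{Mag24} and Hide-Petri
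\cite{HP24} showed that the bass notes of arithmetic surfaces are dense in
$[0, 1/4]$.

The results on surfaces rest on random permutation representations of free
groups. A lattice acting on $\HH^3$ is far from free, and covers that factor
through a free product lose part of the gap. The closest work to ours, by
Hide, Petri, Roig-Sanchis and Thomas, takes this route and obtains part of the
interval.

\begin{theorem}[\cite{HPRT25}]
  The set $\overline{\Bass}$ contains $[0, \lambda_*]$, where $\lambda_*$ is
  the bottom of the spectrum of a specific infinite-volume orbifold and
  $0.0014 < \lambda_* < 0.88$.
\end{theorem}

Near the upper end, congruence manifolds are known to have
$\lambda_1 \geq 975/1024$ \cite{BB11}. Magee-Thomas \cite{MT23} obtained gaps
tending to $1$ for flat unitary bundles and conjectured the analogue for covers.
Near the lower end, Mukherjee \cite{Muk26} constructs covers whose lowest
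eigenvalues, after rescaling, approximate those of a weighted graph.

Our grafting resembles the surgery that Paredes \cite{Par20}, following
\cite{Kah95,AGS19}, uses to remove short cycles from a regular graph. He cuts a
set of edges that are far apart and grafts trees onto the loose ends. Although
the number of cuts is unbounded, the grafts add essentially nothing to the
spectrum outside $[-2\sqrt{d-1}, 2\sqrt{d-1}]$. This works because the cuts are
well separated and what is attached to them is no worse than the universal
cover.

We cut and graft in dimension three, with totally geodesic surfaces as
cuts and funnels in place of trees. The analogy is quantitative. Within distance
$r$ of a leaf of a grafted tree there are about $(d-1)^{r/2}$ leaves, the square
root of the size of a ball. Likewise, a plane in $\HH^3$ grows like $e^r$ while
a ball grows like $e^{2r}$. The new difficulties are that our cuts cross each
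other, and that the expander on which we operate has to be built at the same
time.

\subsection{Our results}

Our main result prescribes all the small eigenvalues, with multiplicity.

\begin{theorem} \label{thm:main}
  Let $k \geq 0$ and $0 \leq \mu_1 \leq \cdots \leq \mu_k \leq 1$. There is a
  sequence $(M_n)$ of closed, connected, orientable, pairwise commensurable
  arithmetic hyperbolic 3-manifolds such that:
  \begin{itemize}
  \item the injectivity radius of $M_n$ tends to infinity;
  \item $\lambda_j(M_n) \to \mu_j$ for $1 \leq j \leq k$;
  \item $\lambda_{k+1}(M_n) \to 1$.
  \end{itemize}
\end{theorem}

By Theorem~\ref{thm:cheng}, no other vector is a limit of
$(\lambda_1, \dots, \lambda_k)$ as the volume grows. We give the construction in
Section~\ref{sec:graft} and finish the proof in Section~\ref{sec:presc}. In
Section~\ref{sec:bass} we treat the bass notes above $1$ and obtain:

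\begin{theorem} \label{thm:sarnak}
  Conjecture~\ref{conj:sarnak} is true.
\end{theorem}

We borrow several ideas. The regluing is a finite field version of
projective bending \cite{JM87}. Producing eigenvalues from randomly thinned
pieces attached to a large expander is the strategy of \cite{DM24}. Subtracting
a low rank part by telescoping follows \cite{Bor20}, and getting a near-optimal
bound from independent choices on a locally cycle-free structure follows
\cite{MOP20}. In place of the trace method of the last two papers we use a
recursion that halves the length of words.

\subsection{Models of covers of the dodecahedron}

Let $P \subset \HH^3 \subset \R^{3,1}$ be the regular right-angled dodecahedron,
with center $o$. Its $i$th face spans a plane $H_i$ with outward unit normal
$v_i$ and reflection $s_i$. We write $i \sim j$ for adjacent faces. For
$i \neq j$ the product $\langle v_i, v_j \rangle$ is $0$ if $i \sim j$, and is
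$-\varphi$ or $-\varphi^2$ otherwise, where $\varphi$ is the golden ratio.

The $s_i$ generate a cocompact arithmetic lattice $W$, with defining relations
$s_i^2 = 1$ and $s_is_j = s_js_i$ for $i \sim j$. The stabilizer of $H_i$ is
$W_i = \langle s_i \rangle \times C_i$, where $C_i = \langle s_j : j \sim i \rangle$.
We write $|w|$ for word length and $d(w) = \dist(o, wo)$. The \textit{normal
form} of $w$ is its lexicographically first reduced word. A contiguous subword
of a normal form is a normal form.

\begin{definition}[$\Delta_\pi$]
  Given a unitary representation $\pi$ of $W$, let $\Delta_\pi$ be the Laplacian
  on vector-valued functions on $\HH^3$ with $f(w\zeta) = \pi(w)f(\zeta)$. Its
  quadratic form is $\int_P |\nabla f|^2$, on the $H^1$ functions on $P$ with
  $\pi(s_i)f = f$ on the $i$th face.
\end{definition}

If $W$ acts on a finite set $V$, with permutation representation $\rho$, then
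$\Delta_\rho$ is the Laplacian of the cover $W \backslash (\HH^3 \times V)$. We
prove the following about the base in Appendix~\ref{sec:neumann}.

\begin{lemma} \label{lem:neumann}
  The first positive Neumann eigenvalue of $P$ is at least $1$.
\end{lemma}

\begin{definition}[Full and thin]
  A set of reflections is \textit{full} if it generates a group that is
  irreducible on $\R^{3,1}$, and \textit{thin} otherwise. We apply the same terms
  to an element of $W$ through the set of letters of its normal form.
\end{definition}

The normals of a full set span $\R^{3,1}$, and the graph that joins
non-orthogonal normals is connected, since the span of each component is
invariant. The next fact collects the counting that we need. Here and below,
$C$ and $c$ are positive constants that may change from line to line.

\begin{fact} \label{fact:count}
  Let $L \geq 1$.
  \begin{enumerate}
  \item[(a)] We have $c|w| \leq d(w) \leq C|w|$. If $|uv| = |u| + |v|$, then
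    $d(uv) \geq d(u) + d(v) - C$.
  \item[(b)] The sum of $e^{-d(m)}$ over thin $m$ with $|m| \leq L$ is at most $CL$.
  \item[(c)] For every conjugate $\Gamma$ of some $W_i$,
    \[
      \sum_{\mathcal{C} \in W/\Gamma}
      \Big(\sum_{u \in \mathcal{C},\, |u| \leq L} e^{-d(u)}\Big)^2 \leq CL^3.
    \]
  \end{enumerate}
\end{fact}
\begin{proof}
  Part (a) is the \v{S}varc-Milnor lemma together with the Morse lemma.

  Suppose that $\Gamma \leq W$ preserves a totally geodesic subspace $H$ of
  dimension at most $2$, and let $o'$ be the projection of $o$ to $H$. Then
  $\dist(o', \gamma o') \leq d(\gamma)$ for $\gamma \in \Gamma$. A ball of radius
  $r$ in $H$ is covered by $Ce^r$ unit balls, and each of these contains
  $\gamma o'$ for at most $C$ elements $\gamma$. So, uniformly in $H$,
  \begin{equation} \label{eq:plane}
    \sum_{\gamma \in \Gamma,\, |\gamma| \leq 2L} e^{-d(\gamma)} \leq CL.
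  \end{equation}
  A reducible subgroup of $W$ preserves such an $H$ or fixes an ideal point. In
  the latter case it preserves a point or a line, as $W$ has no parabolic
  elements. This proves (b).

  The left side of (c) is at most
  $\sum_{\gamma \in \Gamma, |\gamma| \leq 2L} \sum_{|u| \leq L} e^{-d(u) - d(u\gamma)}$.
  If $u^{-1}o$ is at distance between $r$ and $r+1$ from the segment
  $[o, \gamma o]$, then $d(u) + d(u\gamma) \geq d(\gamma) + 2r - C$. There are at
  most $CLe^{2r}$ such $u$, and $r \leq CL$. So the inner sum is at most
  $CL^2e^{-d(\gamma)}$, and we conclude by \eqref{eq:plane}.
\end{proof}

\section{Grafting along surfaces} \label{sec:graft}

Fix $\theta_1, \dots, \theta_k \in (0,1)$ and let $L$ be a large integer.
Constants may depend on $k$. We call a number or an operator \textit{negligible}
if its norm is $O(e^{-cL^2})$, and we write $\approx$ for equality up to a
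negligible error. A sum of $e^{O(L)}$ uniformly negligible terms is negligible.

We will make $W$ act on a set $V = G \times B$. The coordinate in $G$ describes a
random manifold whose surfaces stay far from themselves. The coordinate in $B$
indexes copies of this manifold, which we cut along the surfaces and glue to
each other. There are $k$ special copies, and the $j$th one is left uncut along
about a $\theta_j$ fraction of its surfaces.

Pick a prime $p \equiv 19 \pmod{20}$ with $e^{L^4} \leq p \leq 2e^{L^4}$. Then $5$
is a square modulo $p$ and $-1$ is not. The $v_i$ span a free $\Z[\varphi]$-module
of rank $4$. We write vectors and matrices in a basis of this module and reduce
them by a homomorphism $\Z[\varphi] \to \F_p$. By taking norms we see that
\begin{equation} \label{eq:height}
  \text{a nonzero element of $\Z[\varphi]$ with both conjugates of size
  $e^{O(L)}$ is nonzero in $\F_p$.}
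\end{equation}

\begin{definition}[Bending matrices]
  For a unit vector $\nu$, let $h_\nu(y) = 1 + (y - 1)\nu\langle \nu, \cdot \rangle$.
  This matrix scales $\nu$ by $y$ and fixes $\nu^\perp$. We put $h_i = h_{v_i}$,
  $b_i(y) = s_ih_i(y)$ and $\ell_i = \langle v_i, \cdot \rangle$.
\end{definition}

Note that $b_i(y)b_i(y^{-1}) = 1$ and $\ell_ib_i(y) = -y\ell_i$. If $j \sim i$, then
$\ell_ib_j(y) = \ell_i$ and the matrices with indices $i$ and $j$ commute.

Let $\square$ be the group of nonzero squares in $\F_p$. Let
$G = \GL_4(\F_p)/\square$, and let $B = \mathrm{PSL}_4(\F_p)$, which we view as the
matrices of square determinant modulo scalars. Let $Z_i \leq B$ consist of the
classes of matrices that commute with $v_i\ell_i$. The first item below is our
version of choosing the cuts far apart.

\begin{proposition} \label{prop:choices}
  There are a list $Y$ of elements of $\square$, closed under inversion, and
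  points $z_1, \dots, z_k \in B$ such that:
  \begin{enumerate}
  \item[(a)] If $q \leq 3L$, $s_{i_1} \cdots s_{i_q} \notin W_i$ and
    $y_1, \dots, y_q \in Y$, then $\ell_ib_{i_1}(y_1) \cdots b_{i_q}(y_q)$ is not
    proportional to $\ell_i$.
  \item[(b)] Every nontrivial character of $\square$ has negligible average over $Y$.
  \item[(c)] For each $i$ the cosets $Z_iz_j$ are distinct. If $\{s_i\}_{i \in T}$
    is full and $j : T \to [k]$ is not constant, then
    $\bigcap_{i \in T} Z_iz_{j(i)} = \emptyset$.
  \end{enumerate}
\end{proposition}
\begin{proof}
  Let $Y$ consist of $\lceil e^{L^2} \rceil$ independent uniform samples from
  $\square$ and their inverses. By Hoeffding's inequality and a union bound, (b)
  holds with probability $1 - o(1)$.

  For (a), fix $i$, the word, and the positions in the list of $y_1, \dots, y_q$.
  There are $e^{O(L^3)}$ choices. The $2 \times 2$ minors of the two covectors are
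  Laurent polynomials in the samples, and clearing denominators leaves degree at
  most $3L$. When all samples equal $1$, the product is
  $s_{i_1} \cdots s_{i_q} \notin W_i$, so some minor is nonzero by
  \eqref{eq:height}. By the Schwartz-Zippel lemma it vanishes with probability at
  most $3L/|\square|$, and a union bound finishes (a).

  For (c), choose the $z_j$ independently and uniformly. An element of $Z_i$
  preserves the line through $v_i$ and its orthogonal complement. Hence
  $|Z_i| = O(p^9)$ and $|Z_i \cap Z_{i'}| = O(p^5)$ for $i \neq i'$, while
  $|B| = \Theta(p^{15})$. So the cosets are distinct with probability $1 - o(1)$.
  Since $|T| \geq 4$, a nonconstant map $j$ either takes at least three values, or
  takes two values and repeats one. The expected size of the intersection is then
  $O(p^{15 - 18})$ or $O(p^{15 - 6 - 10})$, respectively.
\end{proof}

We can now describe the action. Let $\mathbb{P}$ be the projective space of
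covectors and put $n = |\mathbb{P}|$. For $x \in G$, the covector $\ell_ix$ is
defined up to $\square$. Each $a \in \mathbb{P}$ consists of two such classes. We
call one of them positive, and this defines a sign $\sigma_i(x) = \pm 1$. Let
\[
  V_{i,a} = \{(x, z) \in V : [\ell_ix] = a\}, \qquad \text{so that } |V_{i,a}| = |V|/n.
\]

\begin{definition}[The random action]
  Give each pair $(i, a)$ an independent \textit{label} $(y, y', R)$. Its entries
  are independent, with $y$ uniform in $Y$, $y'$ uniform in $\square$, and
  $R \subseteq [k]$ containing each $j$ with probability $\theta_j$. For
  $(x, z) \in V_{i,a}$ and $\sigma = \sigma_i(x)$, use the label of $(i, a)$ to set
  \[
    t_i(x, z) =
    \begin{cases}
      (b_i(y^\sigma)x,\ z) & \text{if } z \in Z_iz_j \text{ for some } j \in R,\\
      (b_i(y^\sigma)x,\ h_i(y'^\sigma)z) & \text{otherwise.}
    \end{cases}
  \]
\end{definition}

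The map $t_i$ preserves $[\ell_ix]$ and $Z_iz$ and reverses $\sigma_i$, so it is an
involution. If $i' \sim i$, then $t_{i'}$ preserves $\ell_ix$ and $Z_iz$, so $t_i$ and
$t_{i'}$ commute. Thus $s_i \mapsto t_i$ is an action of $W$. We write $\rho$ for the
representation on $\ell^2(V)$ and put $M = W \backslash (\HH^3 \times V)$.

\subsection{Analyzing the injectivity radius of $M$}

A \textit{walk along a word} applies the corresponding maps $t_i$ from right to
left, where we allow a different labeling at each step. A step $t_i$ taken from
$V_{i,a}$ \textit{reads} the pair $(i, a)$.

\begin{fact} \label{fact:sep}
  Consider a walk along a word of length at most $3L$ that represents $w$. If
  $w \notin W_i$, it cannot start and end in the same $V_{i,a}$. If the word is
  reduced, the walk reads no pair twice.
\end{fact}
\begin{proof}
  The first claim is Proposition~\ref{prop:choices}(a). The second follows
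  because $w' \notin W_i$ whenever $s_iw's_i$ is reduced.
\end{proof}

Opposite faces have $W_i \cap W_{i'} = \{1\}$, so no $w \neq 1$ with $|w| \leq 3L$
fixes a point of $V$. Every torsion element of $W$ is conjugate to one of length at
most $3$, and every element of translation length $r$ is conjugate to one of length
at most $Cr + C$. Hence $M$ is a closed manifold with injectivity radius at least
$cL$.

Let $\sgn(x)$ be the Legendre symbol of $\det x$. Every $t_i$ reverses $\sgn$, so
$M$ is orientable. Connectedness will follow from the spectrum.

\subsection{Analyzing the expected gluing}

Let $\bt_i = \E t_i$, and let $\bt_w$ be the product of these self-adjoint
contractions along the normal form of $w$. We show that $\bt_w$ has essentially
bounded rank once $w$ is full. In any unitary representation, let $A_\nu$ be the
projection that averages over $h_\nu(\square)$, and put $A_i = A_{v_i}$. The next lemma
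uses the multiplicity argument of Sarnak-Xue \cite{SX91}.

\begin{lemma} \label{lem:mix}
  Let $\nu_1, \dots, \nu_q$, with $q \leq L$, be vectors of the form $wv_i$ with
  $|w| \leq L$, whose reflections form a full set. In any unitary representation of
  $\GL_4(\F_p)$ without nonzero $\SL_4(\F_p)$-fixed vectors,
  $Q = A_{\nu_1} \cdots A_{\nu_q}$ is negligible.
\end{lemma}
\begin{proof}
  We first work over $\C$. Put $N_{ab} = \nu_a\langle \nu_b, \cdot \rangle$ and
  $g_{ab} = \langle \nu_a, \nu_b \rangle$. Then
  \begin{gather*}
    [N_{aa}, N_{bb}] = g_{ab}(N_{ab} - N_{ba}), \qquad
    [N_{aa}, N_{ab} - N_{ba}] = N_{ab} + N_{ba} - 2g_{ab}N_{aa}, \\
    [N_{ab}, N_{bc}] = N_{ac} - g_{ac}N_{bb}.
  \end{gather*}
  The non-orthogonality graph is connected, so the Lie algebra generated by the
  $N_{aa}$ contains every $N_{ab}$ and equals $\mathfrak{gl}_4$. Thus the groups
  $h_{\nu_a}(\C^*)$ generate a Zariski dense subgroup of $\GL_4$.

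  The closure of a product of such groups is irreducible, and unless it is $\GL_4$,
  some further factor increases its dimension. So there are $a_1, \dots, a_{16}$ for
  which $(y_1, \dots, y_{16}) \mapsto \prod_e h_{\nu_{a_e}}(y_e)$ is dominant. Its
  Jacobian determinant is a nonzero polynomial, and it stays nonzero over $\F_p$ by
  \eqref{eq:height}.

  Now $(QQ^*)^{16}$ is the expectation of a product of $32q$ matrices $h_{\nu_a}(y)$
  with independent uniform $y \in \square$, and $a_1, \dots, a_{16}$ is a subsequence of
  its indices. The Jacobian determinant in these 16 variables is a polynomial of
  degree at most $512L$ in all the variables. It is nonzero, as we see by setting the
  others to $1$. So it vanishes with probability $O(L/p)$.

  Let $\mu$ be the law of the product, restricted to the event that the Jacobian does
  not vanish. Once the other variables are fixed, each matrix has at most $16^{16}$
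  preimages with nonzero Jacobian, by B\'ezout's theorem. Hence
  $\mu(g) \leq C/|\GL_4(\F_p)|$ for all $g$. By Plancherel's formula, every irreducible
  representation $\tau$ has $\dim \tau \cdot \|\tau(\mu)\|^2 \leq C$. The ones that occur
  here are nontrivial on a copy of $\SL_2(\F_p)$, so $\dim \tau \geq (p-1)/2$.
  Therefore $\|Q\|^{32} \leq Cp^{-1/2}$.
\end{proof}

Let $f_0 \in \ell^2(B)$ be the normalized indicator of $B \setminus \{z_1, \dots, z_k\}$,
let $f_j = \delta_{z_j}$, and put $\theta_0 = 1$. We denote by $e_\alpha$ the $2k + 2$
orthonormal vectors
\[
  |G|^{-1/2}\,1 \otimes f_j \ \ (\text{with } \theta_\alpha = \theta_j), \qquad
  |G|^{-1/2}\,\sgn \otimes f_j \ \ (\text{with } \theta_\alpha = -\theta_j),
\]
and by $J$ the orthogonal projection onto their span.

\begin{proposition} \label{prop:mean}
  We have $\bt_ie_\alpha \approx \theta_\alpha e_\alpha$. If $m$ is full and $|m| \leq L$,
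  then $(1 - J)\bt_m \approx 0$.
\end{proposition}
\begin{proof}
  We have $\bt_i = S_i \otimes T_i$. Here $S_i$ is the average of $b_i(y)$ over $Y$, so
  $S_i \approx s_iA_i$ by Proposition~\ref{prop:choices}(b). Writing $\chi_{ij}$ for
  multiplication by the indicator of $Z_iz_j$, we have
  \[
    T_i = A_i + \sum_{j=1}^k \theta_j\chi_{ij}(1 - A_i).
  \]
  The first claim follows, since $S_i1 = 1$, $S_i\,\sgn = -\sgn$, $T_i1 = 1$ and
  $A_i\delta_{z_j} \approx 0$.

  Let $m = s_{i_1} \cdots s_{i_q}$. It is enough to show that, up to negligible errors,
  $S_{i_1} \cdots S_{i_q}$ has range in the span of $1$ and $\sgn$, and
  $T_{i_1} \cdots T_{i_q}$ has range in the span of the $f_j$.

  We have $S_{i_1} \cdots S_{i_q} \approx A_{\nu_1} \cdots A_{\nu_q}m$ with
  $\nu_e = s_{i_1} \cdots s_{i_e}v_{i_e}$. The reflections in the $\nu_e$ generate the same
  group as the letters of $m$. The $\SL_4$-invariant functions on $G$ are spanned by $1$
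  and $\sgn$, so Lemma~\ref{lem:mix} gives what we need.

  Expand $T_{i_1} \cdots T_{i_q}$ into $e^{O(L)}$ terms, in which each position carries
  $A_i$, $\chi_{ij}$ or $\chi_{ij}A_i = A_i\chi_{ij}$. There are three kinds of terms.
  \begin{itemize}
  \item \textit{Only $A$'s.} By Lemma~\ref{lem:mix}, applied in
    $\ell^2(\mathrm{PGL}_4(\F_p)) \supset \ell^2(B)$, this term is the projection onto the
    constants up to a negligible error.
  \item \textit{Only $\chi$'s.} By Proposition~\ref{prop:choices}(c) the term vanishes
    unless a single $j$ occurs. A matrix that commutes with every $v_{i_e}\ell_{i_e}$ has
    the $v_{i_e}$ as eigenvectors, with equal eigenvalues on non-orthogonal ones, so it is
    scalar. Thus the term is a multiple of the projection onto $\delta_{z_j}$.
  \item \textit{Both occur.} Partially order the positions by the transitive closure of
    ``$e < e'$ and $i_e \not\sim i_{e'}$''. The Hasse diagram is connected because $m$ is
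    full, so some covering pair has an $A_i$ at one end and a $\chi_{i'j}$ at the other.
    Operators of adjacent faces commute, so we can make these two factors consecutive.
    As the word is reduced, $i \neq i'$, and so $h_i(\square) \cap Z_{i'} = \{1\}$. This gives
    $\|A_i\chi_{i'j}\| \leq |\square|^{-1/2}$, and the term is negligible. \qedhere
  \end{itemize}
\end{proof}

Call $S \subseteq V$ a \textit{cylinder} if it has the form $S' \times B$. The maps $t_i$ send
cylinders to cylinders, and for a cylinder we have
\begin{equation} \label{eq:flat}
  \|1_Se_\alpha\|^2 = |S|/|V|, \qquad \|J1_S\|^2 \leq C|S|/|V|.
\end{equation}

\begin{proposition} \label{prop:weak}
  With probability $1 - o(1)$, we have
  $\langle \rho(w)e_\alpha, e_\beta \rangle \approx \theta_\alpha^{|w|}1_{\alpha = \beta}$
  for all $\alpha, \beta$ and all $|w| \leq 3L$.
\end{proposition}
\begin{proof}
  Revealing labels along a walk and using Fact~\ref{fact:sep} gives $\E\rho(w) = \bt_w$.
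  So the claim holds in expectation. Changing one label changes $\rho(w)$ only on a
  cylinder of density at most $3L/n$. By \eqref{eq:flat}, this changes the inner product by
  at most $6L/n$. There are $12n$ labels, so the Efron-Stein inequality bounds the variance
  by $CL^2/n$. Now apply Chebyshev's inequality and a union bound.
\end{proof}

\subsection{Bounding the fluctuations}

Let $\trho(w)$ be the product of the operators $(1 - J)t_i$ along the normal form of $w$, and
let $\brho(w)$ be the product of the operators $(1 - J)\bt_i$. These are contractions. By
Proposition~\ref{prop:mean}, $J$ commutes with each $\bt_i$ up to a negligible error, and so
\begin{equation} \label{eq:full}
  \brho(m) \approx 0 \quad \text{if $m$ is full and } |m| \leq L.
\end{equation}

For a random matrix $F$ we write $\|F\|_{L^2} = (\E\|F\|^2)^{1/2}$, with the operator norm
inside. Let $U(q)$ be the supremum of $\|\sum_{|w| \leq q} c(w)\trho(w)\|_{L^2}$ over all
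deterministic coefficients with $|c(w)| \leq e^{-d(w)}$. The main estimate of the paper is the
following.

\begin{proposition} \label{prop:strong}
  $U(L) \leq e^{O(\log^2 L)}$.
\end{proposition}

We need three tools. The first is the noncommutative Khintchine inequality, combined with the
usual symmetrization.

\begin{lemma}[{see \cite[Section 4.1]{Tro15}}] \label{lem:nck}
  If $F_a$ are independent centered random $N \times N$ matrices, then
  \[
    \E\Big\|\sum_a F_a\Big\|^2 \leq
    C\log(2N)\,\E\Big(\Big\|\sum_a F_a^*F_a\Big\| + \Big\|\sum_a F_aF_a^*\Big\|\Big).
  \]
\end{lemma}

The second is a form of the one-block decoupling of O'Donnell-Zhao \cite{OZ16}. Let
$\xi = (\xi_a)$ be finitely many independent variables with finite ranges, and let $\xi'$ be an
independent copy. Let $\xi^S$ be $\xi$ with the coordinates in $S$ taken from $\xi'$.

\begin{lemma} \label{lem:dec}
  Let $F_a(\xi, \eta)$ be matrices with $\E_{\xi'}F_a(\xi, \xi'_a) = 0$ for every $\xi$. Suppose that
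  each entry of $F_a(\cdot, \eta)$ is a sum of functions of at most $L$ coordinates. Then
  \[
    \Big\|\sum_a F_a(\xi^{\{a\}}, \xi_a)\Big\|_{L^2} \leq
    2(L + 1)^2\Big\|\sum_a F_a(\xi, \xi'_a)\Big\|_{L^2}.
  \]
\end{lemma}
\begin{proof}
  Let $\Lambda$ be the norm on the right. For a fixed set $S$, the sum
  $\sum_{a \in S} F_a(\xi^S, \xi_a)$ has the same law as $\sum_{a \in S} F_a(\xi, \xi'_a)$. The latter is a
  conditional expectation of the sum on the right, so its norm is at most $\Lambda$.

  Now let $S$ contain each index independently with probability $\beta$, and put
  $\Psi(\beta) = \E_S\sum_{a \in S} F_a(\xi^S, \xi_a)$. This is a polynomial in $\beta$ of degree at most
  $L + 1$, and $\|\Psi(\beta)\|_{L^2} \leq \Lambda$ on $[0,1]$. The sum on the left is $\Psi'(0)$. Apply
  Markov's inequality for derivatives of polynomials, after composing with a norming linear
  functional.
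\end{proof}

The third tool says that the projections $J$ hardly affect what happens near one cut. Fix $i$,
and let $\Pi_a$ be the projection onto $\ell^2(V_{i,a})$.

\begin{lemma} \label{lem:local}
  Let $ums_iv$ be a reduced product of length at most $L$. Let $(X, X^0)$ be either
  $(\trho(u)\brho(m)(1 - J),\ \rho(u)\bt_m)$ or $(\trho(v)^*,\ \rho(v^{-1}))$. Then:
  \begin{enumerate}
  \item[(a)] $X\Pi_a \approx X^0\Pi_a$;
  \item[(b)] changing the label of $(i, a)$ changes $X\Pi_a$ by at most $e^{O(L)}/n$ in norm.
  \end{enumerate}
\end{lemma}
\begin{proof}
  Write each factor $\bt_j$ as an average over an auxiliary labeling, and expand each $1 - J$. Then $X$
  is an average of sums of $e^{O(L)}$ terms $\pm g_0Jg_1 \cdots Jg_r$, where each $g_e$ is a product of
  maps $t_j$. The terms with $r = 0$ give $X^0$. For the others, \eqref{eq:flat} gives
  $\|Jg_r\Pi_a\| \leq Cn^{-1/2}$. This proves (a).

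  Consider the walk defined by $g_r$ from a point of $V_{i,a}$. We can precede it by a step that reads
  $(i, a)$, and the word stays reduced. By Fact~\ref{fact:sep} the walk itself never reads $(i, a)$, so
  $g_r\Pi_a$ does not depend on that label. Each $g_e$ with $e < r$ changes only on a cylinder of density
  at most $L/n$, so $g_eJ$ changes by at most $C\sqrt{L/n}$. Multiplying by $\|Jg_r\Pi_a\|$ proves (b).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:strong}]
  Let $1 \leq q \leq L$ and put $U' = U(\lfloor q/2 \rfloor) \geq 1$. Since $U(0) = 1$, it suffices to show
  that $U(q) \leq L^7U'$.

  \textit{Splitting the words.} Let $u$ be the first $\lfloor |w|/2 \rfloor$ letters of $w$. Go through the
  remaining letters from left to right, writing $t_i = \bt_i + (t_i - \bt_i)$. Stop when the second
  summand is chosen, when the averaged letters become full, or when the word ends. By \eqref{eq:full},
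  \[
    \trho(w) \approx \sum_{\substack{w = ums_iv \\ m \text{ thin}}}
    \trho(u)\brho(m)(1 - J)(t_i - \bt_i)\trho(v)
    \ + \ 1_{\{u^{-1}w \text{ thin}\}}\,\trho(u)\brho(u^{-1}w),
  \]
  where the sum is over splittings of the normal form, and $|u|, |v| \leq \lfloor q/2 \rfloor$.

  Multiply by $c(w)$ and sum over $w$. By Fact~\ref{fact:count}(a), the last terms with a given
  $m = u^{-1}w$ contribute at most $Ce^{-d(m)}U'$. The other terms with a given $m$ and $i$ add up to
  \[
    F = \sum_{u, v} c(u, v)X_u(t_i - \bt_i)\trho(v), \qquad X_u = \trho(u)\brho(m)(1 - J),
  \]
  where $|c(u, v)| \leq Ce^{-d(u) - d(m) - d(v)}$ and only reduced products $ums_iv$ of length at most $L$
  occur. We will prove that
  \begin{equation} \label{eq:goal}
    \|F\|_{L^2} \leq CL^{11/2}e^{-d(m)}U'.
  \end{equation}
  Summing over $i$ and thin $m$ with Fact~\ref{fact:count}(b) then finishes the proof.

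  \textit{Decoupling.} We have $t_i - \bt_i = \sum_a D_a$, where $D_a = \Pi_aD_a\Pi_a$ is self-adjoint and
  centered, has norm at most $2$, and depends only on the label $\xi_a$ of $(i, a)$. Let $\xi$ be the whole
  labeling and put
  \[
    F_a(\xi, \eta) = \sum_{u, v} c(u, v)X_uD_a(\eta)\trho(v),
  \]
  with $X_u$ and $\trho(v)$ computed from $\xi$. (For the labels of other faces we take the zero matrix.)
  Then $F = \sum_a F_a(\xi, \xi_a)$.

  We claim that $F \approx \sum_a F_a(\xi^{\{a\}}, \xi_a)$. Fix $u$ and $v$, and let $\varepsilon_a$ and
  $\varepsilon'_a$ be the changes in $X_u\Pi_a$ and $\Pi_a\trho(v)$ when $\xi_a$ is resampled. The total
  change is
  \[
    \Big(\sum_a \varepsilon_aD_a\Big)\trho(v) + X_u\Big(\sum_a D_a\varepsilon'_a\Big)
    + \sum_a \varepsilon_aD_a\varepsilon'_a.
  \]
  The $\Pi_a$ are mutually orthogonal, so Lemma~\ref{lem:local}(b) and Cauchy-Schwarz bound each of the
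  three terms by $e^{O(L)}n^{-1/2}$. This proves the claim.

  Each entry of a matrix $t_j$ depends on one label, so Lemma~\ref{lem:dec} applies. From now on write
  $F_a = F_a(\xi, \xi'_a)$ and $D_a = D_a(\xi'_a)$. Given $\xi$, the $F_a$ are independent and centered, and
  $\log |V| = O(L^4)$. By Lemmas~\ref{lem:dec} and~\ref{lem:nck}, \eqref{eq:goal} follows from
  \begin{equation} \label{eq:var}
    \E\Big\|\sum_a F_a^*F_a\Big\| + \E\Big\|\sum_a F_aF_a^*\Big\| \leq CL^3e^{-2d(m)}U'^2.
  \end{equation}

  \textit{Using the separation of the cuts.} Put $\Sigma_u = \sum_v c(u, v)\trho(v)$, so that
  $F_a = \sum_u X_uD_a\Sigma_u$. By the definition of $U'$, we have
  $\|\Sigma_u\|_{L^2} \leq Ce^{-d(u) - d(m)}U'$.

  Suppose that functions in the ranges of $\rho(u)\bt_m\Pi_a$ and $\rho(u')\bt_m\Pi_a$ have overlapping
  supports. Then some walk along $m^{-1}u'^{-1}um$ starts and ends in $V_{i,a}$. By Fact~\ref{fact:sep}, $u$
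  and $u'$ lie in the same left coset $\mathcal{C}$ of $mW_im^{-1}$. So different cosets give orthogonal
  ranges, and Lemma~\ref{lem:local}(a) shows that, for every $f$,
  \[
    \|F_af\|^2 \leq 2\sum_{\mathcal{C}}\Big(\sum_{u \in \mathcal{C}} \|D_a\Sigma_uf\|\Big)^2.
  \]
  The factor $2$ absorbs the negligible errors, as there are only $e^{O(L)}$ values of $u$. We sum over $a$,
  using Minkowski's inequality and $\sum_a \|D_ag\|^2 \leq 4\|g\|^2$, and get
  \[
    \Big\|\sum_a F_a^*F_a\Big\| \leq 8\sum_{\mathcal{C}}\Big(\sum_{u \in \mathcal{C}} \|\Sigma_u\|\Big)^2.
  \]
  By Minkowski's inequality again and Fact~\ref{fact:count}(c), the expectation of this is at most
  $CL^3e^{-2d(m)}U'^2$.

  For the other term in \eqref{eq:var}, write $F_a^* = \sum_v \trho(v)^*D_a\Sigma'_v$ with
  $\Sigma'_v = (\sum_u c(u, v)X_u)^*$. We have $\|\Sigma'_v\|_{L^2} \leq Ce^{-d(v) - d(m)}U'$, and the same
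  argument applies with the elements $v^{-1}$ grouped into left cosets of $W_i$.
\end{proof}

\section{Manifolds with prescribed small eigenvalues} \label{sec:presc}

In this section we prove Theorem~\ref{thm:main}. We first study the model suggested by
Proposition~\ref{prop:weak}, and then show that it accounts for all the small eigenvalues of $M$.

\subsection{A dodecahedron with funnels attached}

The following representation is the right-angled case of a well-known deformation of the regular
representation \cite{PS86,GH10}.

\begin{definition}[$\pi_\theta$]
  Let $\theta \in [-1, 1]$ and $\theta' = \sqrt{1 - \theta^2}$. On $\ell^2(W)$, set
  $\pi_\theta(s_i)\delta_w = \delta_{s_iw}$ for $w \notin W_i$. For $w \in C_i$, set
  \[
    \pi_\theta(s_i)\delta_w = \theta\delta_w + \theta'\delta_{s_iw}, \qquad
    \pi_\theta(s_i)\delta_{s_iw} = \theta'\delta_w - \theta\delta_{s_iw}.
  \]
\end{definition}

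These operators are unitary involutions. If $i \sim j$, each coset $\langle s_i, s_j \rangle w$ spans a copy
of $\C^2 \otimes \C^2$ on which $\pi_\theta(s_i)$ and $\pi_\theta(s_j)$ act in different factors. So
$\pi_\theta$ is a representation of $W$.

\begin{fact} \label{fact:coef}
  We have $\langle \pi_\theta(w)\delta_1, \delta_1 \rangle = \theta^{|w|}$, and $\delta_1$ is cyclic if
  $|\theta| < 1$.
\end{fact}
\begin{proof}
  Call $u$ a prefix of $w$ if $|u| + |u^{-1}w| = |w|$. Suppose that $|s_iw| > |w|$ and that $u$ is a prefix
  of $w$. Then $u \notin s_iC_i$, and $s_iu$ is a prefix of $s_iw$. If $u \in C_i$, then $u$ is also a prefix
  of $s_iw$. By induction, $\pi_\theta(w)\delta_1$ is supported on prefixes of $w$, its coefficient at $1$ is
  $\theta^{|w|}$, and its coefficient at $w$ is a power of $\theta'$.
\end{proof}

At distance $r$ from a plane the volume element is $\cosh^2 r$. For a function $g(r)$ and
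$\psi = g\cosh r$, integration by parts gives
\begin{equation} \label{eq:funnel}
  \int_0^T (g'^2 - g^2)\cosh^2 r\,dr = \int_0^T \psi'^2\,dr - \psi(T)^2\tanh T.
\end{equation}
By a \textit{funnel} we mean a union of rays that leave a plane orthogonally on one side. Letting
$T \to \infty$ shows that $\int |\nabla g|^2 \geq \int g^2$ for every $H^1$ function on a funnel, with no
boundary condition. This takes the place of the estimate for the grafted trees in \cite{Par20}.

\begin{proposition} \label{prop:model}
  The spectrum of $\Delta_{\pi_\theta}$ below $1$ consists of at most one eigenvalue, which is simple. There
  is none if $\theta \leq 0$. For $\theta = 1$ it equals $0$, and as $\theta$ ranges over $(0, 1)$ it takes
  every value in $(0, 1)$.
\end{proposition}
\begin{proof}
  Unfold $f : P \to \ell^2(W)$ to the function $g(w^{-1}\zeta) = \langle f(\zeta), \delta_w \rangle$ on $\HH^3$,
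  which we may take to be real. The conditions $\pi_\theta(s_i)f = f$ say that $g$ is $H^1$ off the twelve
  planes $H_i$, and that along these planes
  \[
    \sqrt{1 - \theta}\,g_{\mathrm{in}} = \sqrt{1 + \theta}\,g_{\mathrm{out}},
  \]
  where the inner side is the one containing $P$. The planes cut $\HH^3$ into $P$ and finitely many other
  pieces. Each other piece lies beyond some $H_i$, and the only planes that enter that half-space are
  orthogonal to $H_i$. So the piece is a funnel. By \eqref{eq:funnel} and Lemma~\ref{lem:neumann}, we have
  $\int |\nabla g|^2 \geq \int g^2$ whenever $\int_P g = 0$. This proves the first claim.

  Let $r$ be the distance to $o$, so that $\mathrm{div}\,\nabla r \geq 2$. Integrating by parts on each piece
  gives
  \[
    0 \leq \int |\nabla g + g\nabla r|^2 \leq \int (|\nabla g|^2 - g^2)
    + \sum_i \int_{H_i} (g_{\mathrm{in}}^2 - g_{\mathrm{out}}^2)\,\langle \nabla r, v_i \rangle.
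  \]
  Here $\langle \nabla r, v_i \rangle \geq 0$. For $\theta \leq 0$ we have
  $|g_{\mathrm{in}}| \leq |g_{\mathrm{out}}|$, which proves the second claim. For $\theta = 1$, the constant
  $f = \delta_1$ has eigenvalue $0$.

  Finally, let $0 \leq \theta < 1$ and $\kappa = \sqrt{(1 - \theta)/(1 + \theta)}$. Let
  $b(\zeta) \in \{0, 1, 2, 3\}$ count the planes $H_i$ that separate $\zeta$ from $o$. The admissible functions
  are $g = \kappa^b\psi$ with $\psi \in H^1(\HH^3)$, so the bottom of the spectrum is
  \[
    \inf_\psi \frac{\int \kappa^{2b}|\nabla\psi|^2}{\int \kappa^{2b}\psi^2}.
  \]
  This is continuous in $\kappa \in (0, 1]$ and equals $1$ at $\kappa = 1$. Taking $\psi$ equal to $1$ on $P$
  shows that it tends to $0$ with $\kappa$.
\end{proof}

\subsection{From the model to the manifold}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
  By a diagonal argument we may assume that all $\mu_j \in (0, 1)$. Put $\mu_0 = 0$ and $\mu_{k+1} = 1$. Choose
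  $\theta_j$ so that $\Delta_{\pi_{\theta_j}}$ has the eigenvalue $\mu_j$, and build $M$ as in
  Section~\ref{sec:graft}. Let $\pi = \bigoplus_\alpha \pi_{\theta_\alpha}$, and let $e'_\alpha$ be the vector
  $\delta_1$ of the summand $\alpha$. By Proposition~\ref{prop:model}, the spectrum of $\Delta_\pi$ below $1$ is
  exactly $\mu_0, \dots, \mu_k$.

  We use the standard fact that integration against a radial kernel $h(\dist(\zeta, \zeta'))$ is a function of
  the Laplacian, whose value at $1 - s^2$ is
  \[
    4\pi\int_0^\infty h(r)\,\frac{\sinh sr}{s}\,\sinh r\,dr.
  \]
  Let $K_0 = \Phi(\Delta)$ be the operator given by $h = 1_{[0,1]}$. The function $\Phi$ is strictly decreasing on
  $[0, 1]$ and is at most $\Phi(1)$ on $[1, \infty)$.

  Let $K$ be the operator on $M$ given by $h(r) = e^{-r}1_{r \leq cL}$, for a small constant $c$. On
  $L^2(P; \ell^2(V))$ its kernel is $\sum_{|w| \leq L} h(\dist(\zeta, w\zeta'))\rho(w)$, and the coefficients are at
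  most $Ce^{-d(w)}$. Define $\widetilde{K}$ by replacing $\rho$ with $\trho$ in this kernel. We bound
  $\|\widetilde{K}\|^2$ by the integral over $P \times P$ of the squared norm of the kernel, and get
  $\|\widetilde{K}\|_{L^2} \leq CU(L)$. By Proposition~\ref{prop:strong}, we can fix a labeling for which
  $\|\widetilde{K}\| \leq e^{\sqrt{L}}$ and the conclusion of Proposition~\ref{prop:weak} holds.

  Call the functions
  \[
    \sum_{\alpha,\, |w| \leq L} g_{\alpha, w}(\zeta)\rho(w)e_\alpha \qquad \text{and} \qquad
    \sum_{\alpha,\, |w| \leq L} g_{\alpha, w}(\zeta)\pi(w)e'_\alpha
  \]
  \textit{twins} if their common coefficients satisfy $\|g_{\alpha, w}\|_{L^2(P)} \leq e^{O(L)}$. By
  Proposition~\ref{prop:weak} and Fact~\ref{fact:coef}, passing to twins changes the quantities
  $\langle f, f' \rangle$ and $\langle K_0f, f' \rangle$ negligibly.

  \textit{Upper bounds.} The eigenfunction of $\Delta_\pi$ for $\mu_0$ is a constant $e'_\alpha$. By cyclicity, those
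  for $\mu_1, \dots, \mu_k$ can be approximated arbitrarily well by finite sums of the second form, independently of
  $L$. Applying the min-max principle for $K_0$ to their twins gives $\lambda_j(M) \leq \mu_j + o(1)$ for
  $j \leq k$. For $j = k + 1$ this follows from Theorem~\ref{thm:cheng}.

  \textit{Lower bounds.} Fix $\epsilon > 0$ and let $f$ be a unit eigenfunction on $M$ with eigenvalue at most
  $1 - \epsilon$. Then $Kf = \Lambda f$ with $\Lambda \geq e^{c'L}$, where $c' = c'(\epsilon) > 0$. Hence
  \[
    f = \Lambda^{-1}(K - \widetilde{K})f + o(1).
  \]
  For a normal form $w = s_{i_1} \cdots s_{i_q}$, telescoping gives
  \[
    \rho(w) - \trho(w) = \sum_{e=1}^q \rho(s_{i_1} \cdots s_{i_{e-1}})\,J\,t_{i_e}\,\trho(s_{i_{e+1}} \cdots s_{i_q}).
  \]
  So $(K - \widetilde{K})f$ has the first form above, and $f$ is within $o(1)$ of a function that has a twin.

  Suppose that $j \leq k + 1$ and $\lambda_j(M) \leq 1 - \epsilon$. Applying this to the first $j + 1$ eigenfunctions,
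  we get a space of dimension $j + 1$ in the model on which the Rayleigh quotient of $K_0$ is at least
  $\Phi(\lambda_j(M)) - o(1)$. By min-max, $\Phi(\mu_j) \geq \Phi(\lambda_j(M)) - o(1)$. In all cases we therefore have
  $\lambda_j(M) \geq \min(\mu_j, 1 - \epsilon) - o(1)$.

  Since $\epsilon$ is arbitrary, $\lambda_j(M) \to \mu_j$ for $j \leq k + 1$ as $L \to \infty$. In particular
  $\lambda_1(M) > 0$ for large $L$, so $M$ is connected. It is a finite cover of $W \backslash \HH^3$, and we checked the
  remaining properties in Section~\ref{sec:graft}.
\end{proof}

\section{The bass note spectrum} \label{sec:bass}

To prove Theorem~\ref{thm:sarnak} we still need infinitely many bass notes above $1$. We get them from Coxeter prisms that
develop a cusp, by separating variables as in the classical gap estimates for the modular group.

Use cylindrical coordinates around a geodesic, in which the metric is $dr^2 + \cosh^2 r\,dz^2 + \sinh^2 r\,d\omega^2$. For
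an integer $N \geq 7$, define $r_0$ and $h$ by $\cosh r_0\sin(\pi/N) = \sinh r_0\sinh h = 1/2$, and let
\[
  Q_N = \{0 \leq z \leq h,\ \ 0 \leq \omega \leq \pi/N,\ \ \tanh r\cos\omega \leq \tanh r_0\cosh z\}.
\]
The last face is a plane. It is orthogonal to the faces $z = 0$ and $\omega = 0$, and it meets the other two at angle
$\pi/3$. So $Q_N$ is a Coxeter polyhedron, and it defines an orbifold whose spectrum is its Neumann spectrum. On $Q_N$ we
have $r \leq r_1$, where $\cosh^2 r_1 = 2\cosh^2 r_0 - 1/2$, so $Q_N$ is compact. As $N \to \infty$ we have $r_0 \to \infty$ and
$r_1 - r_0 \to \frac12\log 2 < 0.35$.

\begin{proposition} \label{prop:prism}
  For large $N$ we have $\lambda_1(Q_N) > 1$.
\end{proposition}
\begin{proof}
  Let $Q^-$ and $Q^+$ be the parts of $Q_N$ with $r \leq r_0$ and $r \geq r_0$, and let $S$ be their common boundary. It is
  enough to show that $\int |\nabla g|^2 > \int g^2$ for every nonzero $g$ with $\int_S g = 0$.

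  The level sets of $r$ in $Q^-$ are flat rectangles with sides at most $1/2 + o(1)$. So their positive Neumann eigenvalues
  exceed $37$. On $Q^-$ write $g = g_0(r) + g_1$, where $g_1$ has mean zero on each rectangle. This splitting is orthogonal
  for both quadratic forms, and $g_0(r_0) = 0$. The vector field $\eta = \tanh r\,\partial_r$ has divergence $2$, so
  \[
    \int_{Q^-} |\nabla g_0|^2 = \int_{Q^-} |\nabla g_0 + g_0\eta|^2 + \int_{Q^-} (2 - \tanh^2 r)g_0^2 \geq \int_{Q^-} g_0^2.
  \]
  We also have
  $\tanh r_0\int_S g^2 = \int_{Q^-} \mathrm{div}(g_1^2\eta) \leq \int_{Q^-} (6g_1^2 + \frac14(\partial_rg_1)^2)$, and hence
  \[
    \int_{Q^-} (|\nabla g_1|^2 - g_1^2) \geq \int_{Q^-} ((\partial_rg_1)^2 + 36g_1^2) \geq 3\int_S g^2.
  \]
  The radial segments of $Q^+$ have length at most $0.35$, and the volume density increases along them by a factor of at
  most $2.1$. On each of them $g^2 \leq 2g(r_0)^2 + 0.7\int (\partial_rg)^2\,dr$. So
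  \[
    \int_{Q^+} g^2 \leq 1.5\int_S g^2 + 0.6\int_{Q^+} |\nabla g|^2.
  \]
  Together the three bounds give $\int |\nabla g|^2 \geq \int g^2$. Equality would force $g_0 = g_1 = 0$ on $Q^-$ and
  $\nabla g = 0$ on $Q^+$, and so $g = 0$.
\end{proof}

The orientation cover of $Q_N$ adds only Dirichlet eigenvalues, which exceed $1$. So there are orientable examples as well.

\begin{proof}[Proof of Theorem~\ref{thm:sarnak}]
  Theorem~\ref{thm:main} with $k = 1$ gives $[0, 1] \subseteq \overline{\Bass}$. Let $E = \Bass \cap (1, \infty)$.

  By Theorem~\ref{thm:cheng}, an orbifold with $\lambda_1 \geq 1 + \epsilon$ has diameter at most $2\pi/\sqrt{\epsilon}$, so it is
  compact and has bounded volume. By the J{\o}rgensen-Thurston theory for orbifolds \cite{DM94}, any infinite sequence of
  distinct hyperbolic 3-orbifolds of bounded volume has a subsequence that converges geometrically to a cusped orbifold. Along
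  that subsequence the diameters are unbounded. So only finitely many orbifolds have $\lambda_1 \geq 1 + \epsilon$. It follows
  that $E$ is bounded and discrete, and that $\overline{\Bass} = [0, 1] \cup E$.

  Finally, $\lambda_1(Q_N) \in E$ for large $N$ by Proposition~\ref{prop:prism}, and $\lambda_1(Q_N) \to 1$ by
  Theorem~\ref{thm:cheng}. Hence $E$ is infinite.
\end{proof}

\section{Open problems}

\begin{itemize}
\item Are there closed hyperbolic 3-manifolds of arbitrarily large volume with $\lambda_1 > 1$?

  The prisms $Q_N$ have bounded volume, and Proposition~\ref{prop:strong} does not exclude eigenvalues that approach $1$ from
  below.
\item Does Theorem~\ref{thm:main} hold in dimension $d \geq 4$, with $(d - 1)^2/4$ in place of $1$?

  There a hyperplane grows like $e^{(d-2)r}$, which is more than the square root of the volume growth. So
  Fact~\ref{fact:count} fails, and a different kind of cut seems necessary.
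\end{itemize}

\appendix

\section{The Neumann gap of the dodecahedron} \label{sec:neumann}

\begin{proof}[Proof of Lemma~\ref{lem:neumann}]
  In the Klein model, $P$ is a Euclidean regular dodecahedron with inradius $5^{-1/4}$ and circumradius $\varrho$, where
  $\varrho^2 = 3\sqrt5 - 6 = 0.7082\ldots$. Its symmetry group is generated by reflections. So every positive eigenvalue has an
  eigenfunction $g$ that is either odd under one of these reflections or invariant under all of them.

  Suppose that $g$ is odd. All the mirrors are equivalent, so we may take the mirror to be $x_1 = 0$ in the usual coordinates,
  where $|x_1| \leq \varphi\varrho/\sqrt3$ on $P$. By convexity and symmetry, each half of $P$ is a union of segments that start
  on the mirror and are normal to it. The length $T$ of such a segment satisfies
  \[
    \sinh^2 T \leq \frac{\varphi^2\varrho^2}{3(1 - \varrho^2)} < 2.12,
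  \]
  so $T < 1.18$ and $T\tanh T < 1$. In \eqref{eq:funnel} we now have $\psi(0) = 0$, and so
  $\int_0^T \psi'^2 \geq \psi(T)^2/T \geq \psi(T)^2\tanh T$. Thus the eigenvalue is at least $1$.

  Suppose instead that $g$ is invariant. Then it has mean zero on a fundamental tetrahedron of the symmetry group, which has
  Euclidean diameter $\varrho$. In the Klein model the volume density is $(1 - |x|^2)^{-2}$, and the hyperbolic energy is at least
  the Euclidean energy. A convex Euclidean domain of diameter $\varrho$ has Neumann gap at least $\pi^2/\varrho^2$
  \cite{PW60,Beb03}. Hence the eigenvalue is at least $\pi^2(1 - \varrho^2)^2/\varrho^2 > 1.18$.
\end{proof}

\end{document}
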